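\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amssymb,enumitem,hyperref}
\newcommand\ZZ{\mathbb Z}
\newcommand\QQ{\mathbb Q}
\newcommand\RR{\mathbb R}
\newcommand\PP{\mathbb P}
\newcommand\A{\mathbb A}
\newcommand\TT{\mathbb T}
\newcommand\OO{\mathcal O}
\newcommand\Ad{\mathbf A}
\newcommand\cT{\mathcal T}
\newcommand\cU{\mathcal U}
\newcommand\cS{\mathcal S}
\newcommand\cI{\mathcal I}
\newcommand\cJ{\mathcal J}
\newcommand\p{\mathfrak p}
\newcommand\Nm{\mathfrak N}
\DeclareMathOperator{\pic}{Pic}
\DeclareMathOperator{\eff}{Eff}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\codim}{codim}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

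\title[Points of bounded height and Cox rings]{Points of bounded height on varieties with complete intersection Cox rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count rational points and Campana points on smooth projective varieties over number fields whose Cox ring is a complete intersection with singular locus of large codimension. We obtain the Batyrev--Manin asymptotic, with a power saving, for every big line bundle. For rational points and the anticanonical height the leading constant is Peyre's. The results apply to complete intersections of any shape in any smooth projective toric variety, split or not.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this article Birch's theorem on forms in many variables \cite{Birch} is extended from projective spaces to toric varieties, and more generally to Cox rings. Peyre \cite{Pey01} proposed to attack Manin's conjecture \cite{FMT,BM} for complete intersections in toric varieties by running the circle method on universal torsors. Over $\QQ$, this was carried out by Blomer and Br\"udern \cite{BB} for multihomogeneous diagonal equations and by Schindler \cite{Sch} for bihomogeneous systems. Mignot \cite{Mignot} treated hypersurfaces in split toric varieties whose effective cone is simplicial and whose primitive collections have at least six elements.

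Pieropan and Schindler \cite{PS} used their hyperbola method \cite{hyp} to allow general split toric varieties over $\QQ$. They treat three kinds of equations: linear forms in variables of one degree, forms of a common bidegree in two groups of variables, and, for Campana points, diagonal forms in variables of one degree. In each case they find the leading term for the log anticanonical height, with relative error $(\log\log B)^{O(1)}/\log B$. More recently, Zhao \cite{Zhao} obtained a power saving for Campana points on multihomogeneous diagonal hypersurfaces in products of projective spaces.

Here the shape of the equations, the fan and the number field are arbitrary. The torus need not be split, and the hypersurfaces need not be ample or even nef. We obtain all powers of $\log B$ and a power saving, for every big line bundle. The main hypothesis is Birch's: the singular locus of the affine cone has large codimension.

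The key step is a Weyl inequality which, after the removal of a fixed closed set, holds uniformly in all boxes compatible with the grading. It implies that the normalised number of solutions in a box hardly changes when some long sides are stretched, whatever the lengths of the other sides. This property takes the place of the hyperbola method.

Several ideas in the proof are borrowed. Fixing the short variables in an open set comes from \cite{Sch}, and isolating multihomogeneous components by differencing from \cite{Mignot}; see also \cite{FY} for recent work on weighted forms. We treat differing degrees one after the other, as Browning and Heath-Brown do \cite{BHB}. We use the form of Birch's dichotomy found by Dietmann \cite{Diet} and Schindler \cite{SchWeyl}, and denominators in the ring of integers as in \cite{Skinner,FM}. Counting in boxes indexed by the dual of the effective cone is Peyre's multi-height point of view; see \cite{Bon}.

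\subsection{Results}
Let $V$ be a smooth projective geometrically integral variety of positive dimension over a number field $k$, with $\pic(\overline V)$ free of finite rank. Let $D_1,\dots,D_n$ be distinct prime divisors on $\overline V$, permuted by the Galois group, whose canonical sections $x_1,\dots,x_n$ generate the Cox ring of $\overline V$. Fix integers $m_j\ge1$, with $m_j=1$ unless $D_j$ is defined over $k$, and put $\Delta=\sum_j(1-1/m_j)D_j$. For a polynomial $f(x)$ write $\tilde f(u)=f(u^m)=f(u_1^{m_1},\dots,u_n^{m_n})$.

\begin{definition}\label{def}
These data have \emph{type $(d,R,s)$} if
\begin{enumerate}[label=(\alph*)]
\item the Cox ring is $\bar k[x_1,\dots,x_n]/(f_1,\dots,f_R)$ for a regular sequence of $\pic(\overline V)$-homogeneous polynomials;
\item the $\tilde f_i$ have total degree at most $d$ and no linear terms;
\item as $x_j$ runs over the variables that occur in $f_1,\dots,f_R$, the class $[D_j]/m_j$ takes at most $s$ values, and $D_j$ has at most $s$ conjugates.
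\end{enumerate}
We denote by $\sigma$ the codimension, in the scheme $\widetilde Y=\{\tilde f_1=\dots=\tilde f_R=0\}\subseteq\A^n$, of its singular locus. If $R=0$ then $\sigma=\infty$.

The \emph{multihomogeneous case} is the one in which $\Delta=0$, the divisors in (c) are defined over $k$, and the $f_i$ are multihomogeneous in the groups of variables of equal class, with a common multidegree of total degree $d$.
\end{definition}

Fix a projective model of $V$ over a ring of $S_0$-integers. A rational point outside the support of $\Delta$ is a \emph{Campana point} \cite{PSTV} if, for each $j$ with $m_j>1$ and each place outside $S_0$, its intersection multiplicity with the closure of $D_j$ is $0$ or at least $m_j$. For $\Delta=0$ these are all the rational points.

Let $L$ be a big line bundle on $V$ with an adelic metric that is Lipschitz at the infinite places and locally constant at the finite ones. For $U\subseteq V$ open, let $N_U(B)$ be the number of Campana points in $U$ of height $H_L\le B$. Let $a$ be the least real number with $aL+K_V+\Delta\in\eff(V)$, and let $b$ be the codimension of the minimal face of $\eff(V)$ containing this class.

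\begin{theorem}\label{thm:main}
There is an effective constant $C(d,R,s)$, independent of $k$, with the following property. If the data have type $(d,R,s)$ and $\sigma\ge C(d,R,s)$, then there is a dense open $U\subseteq V\smallsetminus\bigcup_jD_j$ such that, for every $L$ as above,
\[
N_U(B)=B^aP(\log B)+O(B^{a-\delta})
\]
for some polynomial $P$ and some $\delta>0$. If there is a Campana point outside $\bigcup_jD_j$, then $P$ has degree exactly $b-1$. In the multihomogeneous case it suffices that
\begin{equation}\label{eq:explicit}
\sigma\ge(2^d+4s)R(R+1)(d-1).
\end{equation}
\end{theorem}

For rational points we also confirm the constant predicted in \cite{Pey95,BT}. Let $r$ be the rank of $\pic(V)$, let $\tau$ be Peyre's Tamagawa measure, and put
\[
\alpha(V)=\frac1{(r-1)!}\int_{\eff(V)^\vee}e^{\langle\xi,K_V\rangle}\,d\xi,\qquad
\beta(V)=\sharp H^1(k,\pic(\overline V)).
\]

\begin{theorem}\label{thm:Peyre}
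In Theorem \ref{thm:main}, let $\Delta=0$. Then $V(k)$ is dense in the Brauer--Manin set $V(\Ad)^{\Br}$. For $L=-K_V$, the coefficient of $P$ in degree $r-1$ is
\[
\alpha(V)\beta(V)\tau(V(\Ad)^{\Br}),
\]
and the points of $U(k)$ are equidistributed with respect to $\tau$ on $V(\Ad)^{\Br}$.
\end{theorem}

For subvarieties of toric varieties the Cox ring need not be known in advance.

\begin{theorem}\label{thm:toric}
Let $X$ be a smooth projective toric variety over $k$, not necessarily split. Let $D_1,\dots,D_n$ be the torus-invariant prime divisors of $\overline X$, and let $m_j$ be as above. Let $V\subseteq X$ be a smooth closed subscheme, cut out over $\bar k$ by homogeneous elements $f_1,\dots,f_R$ of the Cox ring of $\overline X$ that satisfy \textup{(b)} and \textup{(c)}. Assume that the locus
\begin{equation}\label{eq:locus}
\{u:\tilde f_1(u)=\dots=\tilde f_R(u)=0,\ \operatorname{rank}(\partial\tilde f_i/\partial u_j)<R\}
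\end{equation}
has codimension at least $C(d,R,s)+R$ in $\A^n$. Then $\pic(\overline X)\cong\pic(\overline V)$, and Theorems \ref{thm:main} and \ref{thm:Peyre} apply to $V$ and the divisors $D_j|_{\overline V}$. In the multihomogeneous case $C(d,R,s)$ can be replaced by the bound in \eqref{eq:explicit}.
\end{theorem}

We compare with the three theorems of \cite{PS}. The linear sections of \cite[Theorem 1.1]{PS} have polynomial Cox rings, so they fall under $R=0$; this is the toric case, for which see \cite{BT}.

In \cite[Theorem 1.2]{PS} there are $R$ forms of bidegree $(e_1,e_2)$, and the hypothesis is $n_1+n_2-\max_i\dim V_i^*>3\cdot2^{e_1+e_2}e_1e_2R^3$, where each $V_i^*$ contains \eqref{eq:locus}. (We quote it from \cite[Theorem 1.1]{Sch}. The sum $\dim V_1^*+\dim V_2^*$ printed in \cite{PS} is always at least $n_1+n_2$.) In the range $e_1,e_2\ge2$ of \cite{Sch}, this implies \eqref{eq:explicit} with $s=2$.

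The diagonal forms of \cite[Theorem 1.3]{PS} can now be replaced by arbitrary nonsingular forms, when $V$ is smooth. For diagonal forms, however, \cite{PS} needs far fewer variables. We have not compared the leading constant for $\Delta\ne0$ with the prediction of \cite{CLTT}, and we have not removed the dependence of $C$ on $s$.

The following examples show the scope of the hypothesis.
\begin{itemize}
\item Variables that do not occur in the equations are subject to no condition. So the hypothesis is preserved by products with any smooth projective toric variety, and the Brauer group can be nontrivial.
\item A smooth hypersurface of bidegree $(e,e)$ in the Weil restriction of $\PP^{n-1}$ from a quadratic extension has type $(2e,1,2)$ and $\sigma\ge n-1$.
\item Let $g_1,\dots,g_R$ be $R\ge2$ forms of degrees between $2$ and $d$ that define a smooth complete intersection in $\PP^{n-1}$. The blow-up along it has Cox ring $\bar k[x,y,z]/(g_i(x)-zy_i)_i$, of type $(d,R,R+2)$, and $\sigma=n+1-R$.
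\end{itemize}

Section \ref{sec:setting} contains the geometry and the construction of $U$. The Weyl inequality is proved in Section \ref{sec:Weyl} and applied to boxes in Section \ref{sec:boxes}. Sections \ref{sec:main}, \ref{sec:Peyre} and \ref{sec:toric} contain the proofs of the three theorems.

\section{Cox rings setting}\label{sec:setting}

Until Section \ref{sec:toric} we keep the hypotheses of Theorem \ref{thm:main}. Let $\nu=[k:\QQ]$, let $\OO$ be the ring of integers, and let $k_\infty=k\otimes\RR$. We write $|\cdot|$ for the largest absolute value of the conjugates, and $\Nm$ for the absolute norm. The exponent $\delta>0$ may change from line to line. Implied constants never depend on the box.

In the proof of Proposition \ref{prop:Weyl} we specify a positive integer $A=A(d,R,s)$. Put $K=(R+1)A$, $M=(d+1)^s$, $\ell=2d^2(K+1)+2s$, and
\begin{equation}\label{eq:C}
C_l=2^dMK+2\ell+1+2(l-1)(K+\ell+R-1),\qquad C(d,R,s)=C_s.
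\end{equation}
In the multihomogeneous case we take $A=R(d-1)$, $M=1$ and $\ell=2$ instead. Since $K\ge R+1$, this gives $C_s\le(2^d+4s)K$, which is the bound in \eqref{eq:explicit}. If $R=0$, all statements about the equations below are empty and $\cU=W$.

\subsection{Universal torsors}
Let $G$ be the torus with character group $\pic(\overline V)$. Only finitely many universal torsors $\pi:\cT\to V$ have adelic points. They are twists of each other, the sets $\pi(\cT(k))$ partition $V(k)$, and the sets $\pi(\cT(\Ad))$ have union $V(\Ad)^{\Br_1}$; see \cite{CTS} or \cite[\S\S5.3, 6.1]{Sko}. We may assume that there is such a torsor, and we fix one.

Let $k_j$ be the field of definition of $D_j$. By Hilbert's Theorem 90, the $x_j$ can be taken to be functions on $\overline\cT$ that are permuted by the Galois group. They embed $Y=\operatorname{Spec}\OO(\cT)$ equivariantly in $W=\prod\operatorname{Res}_{k_j/k}\A^1$, with one factor for each \emph{orbit} of coordinates. We identify $W$ with $\A^n_k$ by choosing $k$-bases of the $k_j$ consisting of algebraic integers.

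We have $\cT=Y\smallsetminus Z$, where $Z\subseteq W$ is the zero set of the monomials of a very ample degree \cite[\S1.6]{ADHL}. Over $\bar k$ it is a union of coordinate subspaces of codimension at least $2$.

Call $x_j$ \emph{active} if $Y$ is not invariant under translation in $x_j$. The active variables form a Galois-stable set, and they occur in the $f_i$. Setting the other variables to zero in the $f_i$ gives generators of the ideal $I_Y$ again. So the space of $f\in I_Y$ in the active variables with $\deg\tilde f\le d$ maps onto $I_Y/(x_1,\dots,x_n)I_Y$. Let $E$ be a $G$-stable complement of the kernel, defined over $k$. It has dimension $R$ and generates $I_Y$. For the other torsors we use the twists of $W$ and $E$.

From now on $f_1,\dots,f_R$ denotes a basis of $E$, with coefficients in $\OO$, of eigenvectors for the maximal split subtorus of $G$. Let $\mathfrak a$ be the space of Galois-invariant real linear forms on $\pic(\overline V)$, and let
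\[
\Lambda=\eff(V)^\vee=\{\xi\in\mathfrak a:\langle\xi,D_j\rangle\ge0\text{ for all }j\}.
\]
Each $f_i$ has a degree in $\mathfrak a^\vee$. The Leray form $dx/df$ vanishes nowhere on $\cT$, and its weight is $-K_V$. Hence
\[
\varpi:=-(K_V+\Delta)=\sum_j[D_j]/m_j-\sum_i\deg f_i .
\]
For $\xi\in\mathfrak a$ put
\[
P_j=e^{\langle\xi,D_j\rangle/\nu},\qquad N_i=e^{\langle\xi,\deg f_i\rangle/\nu},\qquad\mathbf N=(N_1\cdots N_R)^\nu.
\]
Let $e^\xi\in G(k_\infty)$ be the element that multiplies each $x_j$ by $P_j$. Then $f_i(x)=N_if_i(e^{-\xi}x)$, and $G(\Ad)=G(\Ad)^1\times e^{\mathfrak a}$.

\subsection{The rank of a polynomial}
For a polynomial $h$ over $\bar k$, let $\rk h$ be the codimension at the origin of $\{\nabla h=0\}$, with $\rk h=\infty$ if $\nabla h(0)\ne0$. By the semicontinuity of fibre dimension, $\rk h\le\rho$ is a closed condition in families. For a set $F$ of variables, $h|_F$ denotes $h$ with these variables set to zero.

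\begin{lemma}\label{lem:rank}\
\begin{enumerate}[label=(\roman*)]
\item We have $\rk(h+h')\le\rk h+\rk h'$. If $h$ has no linear terms, then $\rk h\le\rk h|_F+2\sharp F$.
\item Let $h(x,y)$ satisfy $h(0,y)=0$. Suppose that $\rk h(\cdot,y)\le\rho$ for all $y$ in an irreducible closed set $\mathcal B\ni0$ of codimension $c$. Then $\rk h\le\rho+2c$.
\item If $h(x,y)$ is bihomogeneous of positive degree in $x$, then
\[
\rk h\le2\codim\{\nabla_xh=0\}.
\]
\item Let $h_1(x,y),\dots,h_{R'}(x,y)$, with $R'\le R$, be homogeneous for some positive integral weights, and let $h_i(0,y)=0$. Then the set $\mathcal B$ of those $y$ with $\min_{\lambda\ne0}\rk(\lambda\cdot h)(\cdot,y)\le\rho$ is closed, and
\[
\min_{\lambda\ne0}\rk(\lambda\cdot h)\le\rho+2(\codim\mathcal B+R-1).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) follows from the dimension inequality for intersections. For its second claim, intersect the critical locus of $h|_F$ with the zero sets of the derivatives of $h$ in the variables of $F$.

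For (ii), note that over the generic point of $\mathcal B$ the locus $\nabla_xh=0$ has a component through $x=0$ of codimension at most $\rho$. On it $h$ has zero differential and a zero, so $h$ vanishes. The closure $\mathcal Z$ of this component contains $0\times\mathcal B$ and has codimension at most $\rho+c$. Near a smooth point $y_0$ of $\mathcal B$, choose \'etale coordinates $(y',y'')$ with $\mathcal B=\{y''=0\}$. Since $h$ and $\nabla_xh$ vanish on $\mathcal Z$, and $\mathcal Z\to\mathcal B$ is generically smooth, $\nabla_{y'}h$ also vanishes on $\mathcal Z$. The $c$ equations $\nabla_{y''}h=0$ hold at $(0,y_0)$. So the critical locus of $h$ has codimension at most $\rho+2c$ at $(0,y_0)$, and by semicontinuity at the origin.

For (iii), take a component of $\{\nabla_xh=0\}$ of minimal codimension $c'$. It is stable under scaling $x$ and $y$, so its projection to the $y$-space is a closed cone, of codimension $c\le c'$. The fibres are cones of codimension at most $c'-c$. Now apply (ii).

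For (iv), the pairs $(\lambda,y)$ with $\rk(\lambda\cdot h)(\cdot,y)\le\rho$ form a closed set, where $\lambda\in\PP^{R'-1}$. So $\mathcal B$ is closed. If it is not empty, take a component of the set of pairs of dimension at least $\dim\mathcal B$. It is stable under the weighted scaling, and so contains a point $(\lambda_0,0)$. Its fibre over $\lambda_0$ has a component through $y=0$ of codimension at most $\codim\mathcal B+R-1$. Apply (ii) to $\lambda_0\cdot h$.
\end{proof}

\begin{lemma}\label{lem:big}
Every nonzero $f\in E_{\bar k}$ has $\rk\tilde f\ge\sigma$. The class $\varpi$ is big.
\end{lemma}
\begin{proof}
The critical locus of $\tilde f$ meets $\widetilde Y$ in singular points, and the intersection has codimension at most $\rk\tilde f$ in $\widetilde Y$. This proves the first claim.

For $0\ne\xi\in\Lambda$, give $u_j$ the weight $\langle\xi,D_j\rangle/m_j$, and let $D=\langle\xi,\deg f_i\rangle$ be maximal. If $D=0$, then clearly $\langle\xi,\varpi\rangle>0$. Otherwise let $F$ be the set of variables of weight at least $D/d$. Then $\tilde f_i|_F=0$, so $2\sharp F\ge\sigma>2dR$ by Lemma \ref{lem:rank}(i). Hence $\langle\xi,\varpi\rangle\ge D\,\sharp F/d-RD>0$.
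\end{proof}

\subsection{The open subset}
Group the active variables into \emph{blocks} according to the image of $[D_j]/m_j$ in $\mathfrak a^\vee$. There are $s'\le s$ blocks, and each is a union of orbits. The \emph{length} of block $l$ is $B_l=P_j^{1/m_j}$, for any $x_j$ in it.

Let $\mathcal C\subseteq\RR_{\ge0}^{s'}$ be the cone of those weights on the blocks for which each $\tilde f_i$ is homogeneous, of a degree depending only on $\deg f_i$. It contains $(\log B_l)_l$ for every $\xi\in\Lambda$. A nonempty set of blocks is \emph{admissible} if it is the support of an element of $\mathcal C$. Unions of admissible sets are admissible, and so is the set of all blocks.

\begin{lemma}\label{lem:cut}
There is an effective $\kappa=\kappa(d,s)$ such that for all $\xi\in\Lambda$ and $\Pi>1$ we can write $(\log B_l)_l=\vartheta+\vartheta'$ with $\vartheta,\vartheta'\in\mathcal C$, where the nonzero entries of $\vartheta$ are at least $\log\Pi$ and all entries of $\vartheta'$ are at most $\kappa\log\Pi$.
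\end{lemma}
\begin{proof}
The cone $\mathcal C$ is cut out of the orthant by linear equations with integer coefficients in $[-d,d]$, so there are finitely many possibilities for it. Write $(\log B_l)_l$ as a nonnegative combination of integral generators, and let $\vartheta$ be the sum of the terms with coefficient at least $\log\Pi$.
\end{proof}

Let $J$ be admissible. Write $x=(x_J,y)$, where $x_J$ collects the variables in the blocks of $J$. Let $E_J$ be the space of $f\in E_{\bar k}$ that vanish on $x_J=0$. If $\vartheta\in\mathcal C$ has support $J$, then $E_J$ is spanned by the $f_i$ of positive $\vartheta$-degree. Define
\[
\rk_J(y)=\min\left(2\sharp F+\rk f(u_J^m,y)|_F\right).
\]
The minimum is over $0\ne f\in E_J$ and over the sets $F$ of variables among $u_J$, and the rank is taken in the variables $u_J$. Let
\[
\cU=\{x\in W:\rk_J(y)\ge C_{\sharp J}\text{ for all admissible }J\}.
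\]
This set is open, $G$-stable and defined over $k$. We put
\[
U=\pi(\cU\cap\cT)\smallsetminus\textstyle\bigcup_jD_j .
\]
Over $\bar k$, twisting only rescales the $x_j$. So $U$ is the same for all torsors.

\begin{lemma}\label{lem:open}
Let $J$ be admissible. If the fibre of $\cU$ over $y$ is not empty, then its complement in the space of the $x_J$ has codimension greater than $K+\ell$. The set $U$ is dense in $V$.
\end{lemma}
\begin{proof}
The conditions indexed by sets containing $J$ involve only $y$, so they hold. Let $J'$ be any other admissible set, and let $J''=J\cup J'\supsetneq J'$. For each set $F$ of variables among $u_{J'}$, apply Lemma \ref{lem:rank}(iv) to the $\tilde f_i|_F$ with $f_i\in E_{J'}$, viewed as polynomials in $(u_{J'},u_{J''\smallsetminus J'})$. As the condition for $J''$ holds, the locus where the condition for $J'$ fails has a codimension $c$ with
\[
C_{\sharp J''}\le C_{\sharp J'}-1+2(c+R-1).
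\]
By \eqref{eq:C} we get $c>K+\ell$. The finite map $u\mapsto u^m$ preserves codimensions.

If $J$ is the set of all blocks, its condition holds by Lemmas \ref{lem:big} and \ref{lem:rank}(i). The same argument then shows that $W\smallsetminus\cU$ has codimension greater than $R$. So $\cU$ meets $Y$.
\end{proof}

\subsection{Full numbers and coprimality conditions}
Let $S$ be a large finite set of places that contains the infinite ones. Outside $S$ we may assume that the $k_j$ are unramified and that their chosen bases are integral bases. An element of $\OO$ is \emph{$m$-full} if each of its valuations outside $S$ is $0$ or at least $m$. We adapt the parametrisation used in \cite{BY,PS}.

Let $m\ge2$, and let $\gamma$ run over representatives of $k^\times/k^{\times m}$. The $u\in k$ for which $\gamma u^m$ is an $m$-full integer form a fractional ideal $\mathfrak b_\gamma$. We choose the representatives so that the $\mathfrak b_\gamma$ lie in a fixed finite set of integral ideals, and the conjugates of each $\gamma$ have comparable size.

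The ideal $\mathfrak c_\gamma=\gamma\mathfrak b_\gamma^m$ has exponents in $\{0,m+1,\dots,2m-1\}$ outside $S$, and in $\{0,\dots,m-1\}$ in $S$. It determines $\gamma$ up to $O(1)$ choices. Hence the $\gamma$ have bounded denominators, and
\begin{equation}\label{eq:gamma}
\sum_{|\gamma|>X}|\gamma|^{-\nu/m}\ll X^{-\nu/(2m^2)}.
\end{equation}

Let $\xi\in\Lambda$. We define a measure $\varrho=\prod\varrho_j$ on $W(\OO)$, with one factor for each orbit. If $m_j=1$, then $\varrho_j$ gives mass $P_j^{-[k_j:\QQ]}$ to each point with $|x_j|\le P_j$, and we put $\gamma_j=1$ and $u_j=x_j$. If $m_j=m\ge2$, then
\[
\varrho_j=\frac{P_j^{-\nu/m}}{\sharp\{\zeta\in k:\zeta^m=1\}}\sum_{\Nm\gamma\le P_j^\nu}\ \sum_{\substack{u\in\mathfrak b_\gamma\\|\gamma u^m|\le P_j}}\delta_{\gamma u^m}.
\]
This gives mass $P_j^{-\nu/m}$ to each nonzero $m$-full $x_j$ with $|x_j|\le P_j$. The terms with a given $\gamma$ have mass $O(|\gamma|^{-\nu/m})$. So each $\varrho_j$ has total mass $O(1)$, and every point, including $0$, has mass $O(P_j^{-\delta})$.

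For $x\in W(\OO)$ with nonzero coordinates, let $\mathfrak g(x)$ be the product of the primes $\p\notin S$ with $x\bmod\p\in Z$. For a set $o$ of one or two orbits, let $\mathfrak g_o(x)$ be the product of the $\p\notin S$ such that at least two coordinates in $o$ vanish modulo a prime of $\bar k$ above $\p$. Then $\mathfrak g$ divides $\prod_o\mathfrak g_o$.

\begin{lemma}\label{lem:div}
For every squarefree ideal $\mathfrak q$ of $k_j$ prime to $S$,
\[
\varrho\{x_j\ne0,\ \mathfrak q\mid x_j\}\ll_\varepsilon\Nm\mathfrak q^{-1+\varepsilon}.
\]
The set where the coordinates in $o$ are nonzero and $\Nm\mathfrak g_o>X$ has measure $O(X^{-1/2})$.
\end{lemma}
\begin{proof}
An ideal $\mathfrak q$ of $k_j$ has $O(P^{[k_j:\QQ]}/\Nm\mathfrak q)$ nonzero elements of size at most $P$. This settles the first claim if $m_j=1$. Otherwise it gives the bound
\[
\sum_\gamma\Nm\mathfrak c_\gamma^{-1/m_j}\,\frac{\Nm\gcd(\mathfrak q,\mathfrak c_\gamma)}{\Nm\mathfrak q}\ll\frac1{\Nm\mathfrak q}\prod_{\p\mid\mathfrak q}O(1).
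\]
If $\p\mid\mathfrak g_o(x)$, then in the product of the fields belonging to $o$, the element $x$ is divisible by a squarefree ideal above $\p$ of norm at least $\Nm\p^2$. So the condition $\mathfrak q\mid\mathfrak g_o$ has measure $O(\Nm\mathfrak q^{-2+\varepsilon})$. Now sum over $\Nm\mathfrak q>X$.
\end{proof}

\section{Exponential sums}\label{sec:Weyl}

We begin with a form of Davenport's shrinking lemma for unequal sides. The bilinear step is a variant of \cite[Lemma 3.1]{SchBihom}. For a real multilinear form $\Psi$ on $\ZZ^{n_1}\times\dots\times\ZZ^{n_e}$, put
\[
b_\Psi(X_1,\dots,X_e)=\sum_{h_1,\dots,h_e}\exp(2\pi\mathrm i\Psi(h_1,\dots,h_e))\prod_{i=1}^eX_i^{-n_i}\exp(-\pi|h_i|_2^2/X_i^2).
\]
Poisson summation in any one slot uses the identity
\begin{equation}\label{eq:Poisson}
\sum_{h\in\ZZ}X^{-1}\exp(2\pi\mathrm i\theta h-\pi h^2/X^2)=\sum_{z\in\ZZ}\exp(-\pi X^2(\theta-z)^2).
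\end{equation}
It shows that $b_\Psi$ is positive and nonincreasing in each length. This remains true if each coordinate is given its own length.

\begin{lemma}\label{lem:shrink}
Let $X_1,\dots,X_e\ge T\ge1$. Then
\[
b_\Psi(X_1,\dots,X_e)\ll b_\Psi(T,\dots,T,X_1\cdots X_e/T^{e-1},T,\dots,T)
\]
for some position of the long entry. The implied constant depends only on the $n_i$.
\end{lemma}
\begin{proof}
Consider $b_\Psi(X_1/t,tX_2,X_3,\dots,X_e)$. Fix $h_3,\dots,h_e$ and apply \eqref{eq:Poisson} to $h_2$. The sum over $h_1,h_2$ becomes $(t/X_1)^{n_1}\sum_v\exp(-\pi t^2|v|_2^2)$. Here $v$ runs over the lattice of the vectors
\[
\bigl(h_1/X_1,\ X_2(\Psi(h_1,\cdot,h_3,\dots,h_e)-z)\bigr),\qquad h_1\in\ZZ^{n_1},\ z\in\ZZ^{n_2},
\]
which does not depend on $t$. If $\lambda_i$ are its successive minima, the sum over $v$ is $\asymp\prod_i(1+1/(t\lambda_i))$. So our function is comparable to a Laurent polynomial in $t$ with nonnegative coefficients, which is convex in $\log t$. We may therefore move $t$ from $1$ to an endpoint of $[T/X_2,X_1/T]$, where one of the two lengths is $T$. Repeat this until at most one length exceeds $T$.
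\end{proof}

Let $\mathfrak d$ be the different of $k$, let $\TT=k_\infty/\mathfrak d^{-1}$ with total mass $1$, and let $\psi(z)=\exp(2\pi\mathrm i\Tr z)$. Let $\|z\|$ be the distance from $z$ to $\mathfrak d^{-1}$, so that $\|qz\|\le|q|\,\|z\|$ for $q\in\OO$. A \emph{weight of level $Q_0$} is a function $w(x)=w_*(x)w_0(x)w_\infty(e^{-\xi}x)$ on $W(\OO)$ such that
\begin{itemize}
\item $|w_*|\le1$, and $w_*$ depends on at most two orbits of coordinates;
\item $|w_0|\le1$, and $w_0$ is periodic modulo a positive integer $q_0\le Q_0$;
\item $w_\infty$ is smooth, supported in $|x|<1$, with derivatives of order $p$ of size $O_p(Q_0^p)$.
\end{itemize}
For $\alpha\in\TT^R$ put
\[
\cS(\alpha)=\int_{\cU}w(x)\psi(\alpha\cdot f(x))\,d\varrho(x).
\]
Let $\epsilon_0=2^{-d-1}$ and $A'=A+\epsilon_0/(R+1)$. Let $\mathfrak M(T)$ be the set of $\alpha$ for which there is $0\ne q\in\OO$ with $|q|\le T^{A'}$ and $\|q\alpha_i\|\le T^{A'}/N_i$ for all $i$. Multiplication by $q$ preserves the measure on $\TT$, so
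\begin{equation}\label{eq:meas}
\operatorname{meas}\mathfrak M(T)\ll T^{\nu(K+\epsilon_0)}/\mathbf N.
\end{equation}

\begin{prop}\label{prop:Weyl}
There is $\varepsilon>0$ such that for all large $T$, all $\xi\in\Lambda$ and all weights of level $T^\varepsilon$,
\[
|\cS(\alpha)|\le T^{-\nu(K+2\epsilon_0)}\qquad\text{for }\alpha\notin\mathfrak M(T).
\]
The same holds if some of the $\gamma_j$ are prescribed in the definition of $\varrho$.
\end{prop}
\begin{proof}
Suppose that the inequality fails at $\alpha$. Consider triples $(I,q,Q)$, with $I\subseteq\{1,\dots,R\}$ and $0\ne q\in\OO$, such that
\[
|q|\le Q,\qquad\|q\alpha_i\|\le Q/N_i\quad(i\in I).
\]
We start from $(\emptyset,1,1)$ and show how to enlarge $I$.

\emph{Step 1. The long variables.}
Apply Lemma \ref{lem:cut} with $\Pi=QT^3$, and put $H=\Pi^{(\kappa+1)d}$. Let $\log N$ be the largest $\vartheta$-degree of an $\tilde f_i$ with $i\notin I$, and let $I'$ be the set of $i\notin I$ that attain it. Then $N\le N_i\le N\Pi^{\kappa d}$ for $i\in I'$. If $N=1$, then $\|q\alpha_i\|\ll H/N_i$ trivially, and we can add $I'$ to $I$. So assume that $N>1$. Then the support $J$ of $\vartheta$ is admissible, and $f_i\in E_J$ for $i\in I'$.

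Write $x_j=\gamma_ju_j^{m_j}$. Active variables have $m_j\le d$. By \eqref{eq:gamma}, the terms in which more than $2d^2(K+1)$ active variables have $|\gamma_j|>T$ contribute $O(T^{-\nu(K+1)})$, and we discard them. For any other $\gamma$, let $F$ be the set of variables in the blocks of $J$ that have $|\gamma_j|>T$ or lie in the orbits of $w_*$. Then $\sharp F\le\ell$.

We call the remaining variables in these blocks \emph{free}. A free variable $u_j$ has size $O(B_j')$, where $B_j'=(P_j/|\gamma_j|)^{1/m_j}$. Let $B_l^-$ be the least $B_j'$ of a free variable in block $l$. Then
\begin{equation}\label{eq:long}
B_l^-\ge B_l/T,\qquad B_l^-\ge QT^{1+3\varepsilon}.
\end{equation}

Fix all variables that are not free. If the fibre of $\cU$ is not empty, then by Lemma \ref{lem:open} the condition $x\in\cU$ removes from the space of free variables a subvariety of bounded degree and of codimension at least $K+1$. Restoring its points costs $O(T^{-\nu(K+1)})$ in total. We can therefore fix $\gamma$ and the variables that are not free in such a way that $\rk_J(y)\ge C_1$ and
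\begin{equation}\label{eq:large}
\Bigl(\prod_{j\text{ free}}B_j'\Bigr)^{-\nu}\Bigl|\sum_uw\,\psi(\alpha\cdot g(u))\Bigr|\gg T^{-\nu(K+2\epsilon_0)}.
\end{equation}
Here $g_i$ is $f_i(\gamma u^m)$, viewed as a polynomial in the free variables. The only conditions left in the sum are $u_j\in\mathfrak b_{\gamma_j}$.

\emph{Step 2. Differencing.}
A \emph{pattern} is a multiset $\mathbf l=(l_1,\dots,l_e)$ of blocks containing free variables, with $e\le d$ and $\sum_p\vartheta_{l_p}=\log N$. There are at most $M$ patterns. For $i\in I'$, let $g_i^{\mathbf l}$ be the component of $g_i$ with this multidegree. Since $\tilde f_i$ is $\vartheta$-homogeneous,
\begin{equation}\label{eq:top}
\sum_{\mathbf l}g_i^{\mathbf l}=f_i(\gamma u_J^m,y)|_F .
\end{equation}
Fix a pattern. For $h_p$ in the free part of block $l_p$, put $\Gamma_i(h_1,\dots,h_e)=\partial_{h_1}\cdots\partial_{h_e}g_i^{\mathbf l}$. Differencing with respect to $h_1,\dots,h_e$ lowers the $\vartheta$-degree by at least $\log N$. So it turns $g_i$ into $\Gamma_i$ for $i\in I'$, and it kills $g_i$ for $i\notin I\cup I'$.

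Let $c_0\ll1$ be a positive integer that lies in all $\mathfrak b_\gamma$ and clears the denominators of the $\gamma_j$ and the $\Gamma_i$. Put $q_1=c_0q_0q$. For $i\in I$, write $\alpha_i=a_i/q+\beta_i$ with $a_i\in\mathfrak d^{-1}$ and $|q\beta_i|\le Q/N_i$. Combine $w$, the conditions $u_j\in\mathfrak b_{\gamma_j}$ and the factor $\psi(\sum_{i\in I}\alpha_ig_i)$ into one amplitude. On a progression $u+q_1z$, with $z$ in block $l_e$, its periodic factors are constant. What remains is smooth in $z$ and supported in $|u_j+q_1z_j|\ll B_j'$. Its derivatives of order $p$ are $O_p((QT^{2\varepsilon}/B_{l_e}^-)^p)$. The same holds for products of translates of the amplitude and its conjugate.

Apply Weyl differencing to \eqref{eq:large} in the blocks $l_1,\dots,l_{e-1}$, and then Poisson summation in $z$. For given $h=(h_1,\dots,h_{e-1})$, the normalised inner sum is smaller than any power of $T$ unless
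\[
\Bigl\|q_1\sum_{i\in I'}\alpha_i\Gamma_i(h,\mathbf e)\Bigr\|\le QT^{3\varepsilon}/B_{l_e}^-
\]
for every coordinate vector $\mathbf e$ of the last slot. Choose a $\ZZ$-basis of $\OO$, and let $\Psi=\Tr(q_1\sum_{i\in I'}\alpha_i\Gamma_i)$. By \eqref{eq:Poisson} and monotonicity,
\[
b_\Psi\bigl(B_{l_1}^-,\dots,B_{l_{e-1}}^-,B_{l_e}^-/(QT^{3\varepsilon})\bigr)\gg T^{-\nu(2^{d-1}K+1/2)}.
\]

By \eqref{eq:long} we may apply Lemma \ref{lem:shrink}. Renumber the slots so that the long one is last, and apply \eqref{eq:Poisson} to it. Let $n'$ be the number of coordinates over $k$ in the other slots. We obtain a set $\mathcal H_{\mathbf l}\subseteq\OO^{n'}$ with
\begin{equation}\label{eq:many}
\sharp\mathcal H_{\mathbf l}\gg T^{\nu(n'-2^{d-1}K-1/2)},
\end{equation}
whose elements satisfy $|h|\le T^{1+\varepsilon}$ and, for every coordinate vector $\mathbf e$,
\[
\Bigl\|q_1\sum_{i\in I'}\alpha_i\Gamma_i(h,\mathbf e)\Bigr\|\le\frac{QT^{e-1+4\varepsilon}}{B_{l_1}^-\cdots B_{l_e}^-}.
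\]
The coefficients of $\Gamma_i$ are $O(T^d\Pi^{\kappa d})$, and $B_{l_1}\cdots B_{l_e}\ge N$. So the vectors $v=(c_0\Gamma_i(h,\mathbf e))_{i\in I'}\in\OO^{I'}$ satisfy
\begin{equation}\label{eq:vectors}
|v|\ll H,\qquad\Bigl\|q_1\sum_{i\in I'}\alpha_iv_i\Bigr\|\ll H/\max_{i\in I'}N_i.
\end{equation}

\emph{Step 3. The vectors $v$, taken over all patterns, span $k^{I'}$.}
Otherwise some $0\ne\lambda\in k^{I'}$ is orthogonal to all of them. For each pattern, the variety $\{h:(\lambda\cdot\Gamma)(h,\cdot)=0\}$ then contains $\mathcal H_{\mathbf l}$. A variety of bounded degree and dimension $D$ has $O(X^{\nu D})$ integral points of size at most $X$. By \eqref{eq:many}, our variety has codimension at most $2^{d-1}K$ if $\varepsilon$ is small and $T$ is large.

Pull this cone back along the linear map $u\mapsto(u_{l_1},\dots,u_{l_{e-1}})$. We find that the gradient of $\lambda\cdot g^{\mathbf l}$ in block $l_e$ vanishes in codimension at most $2^{d-1}K$. By Lemma \ref{lem:rank}(iii), $\rk(\lambda\cdot g^{\mathbf l})\le2^dK$. Now \eqref{eq:top} and Lemma \ref{lem:rank}(i) give
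\[
\rk_J(y)\le2\ell+2^dMK<C_1,
\]
a contradiction.

\emph{Step 4. Conclusion.}
Choose a basis of $k^{I'}$ among the $v$, and let $q^+$ be $q_1$ times its determinant. By \eqref{eq:vectors} and Cramer's rule, we get a triple $(I\cup I',q^+,Q^+)$ with
\[
Q^+\ll QT^\varepsilon H^R.
\]
For large $T$ this gives $Q^+T^3\le(QT^3)^{(\kappa+1)dR+2}$. After at most $R$ rounds $I$ contains every index. Hence $\alpha\in\mathfrak M(T)$ if we take
\[
A=3\lceil(\kappa+1)dR+2\rceil^R .
\]

In the multihomogeneous case $\mathcal C$ is the orthant and $B_l^-=B_l$. We take $\Pi=T^{1+3\varepsilon}$ and $J=\{l:B_l\ge\Pi\}$. If $J\ne\emptyset$, there is one round and one pattern. The coefficients of $\Gamma_i$ are $O(\Pi^{d-e})$, and $B_{l_1}\cdots B_{l_e}\ge N_i/\Pi^{d-e}$. So \eqref{eq:vectors} holds with $H=T^{d-1+O(\varepsilon)}$, and $A=R(d-1)$ suffices.

If $J=\emptyset$, then $N_i\le\Pi^d$. Dirichlet's theorem gives $q\ne0$ with $|q|\ll T^{R(d-1)}$ and $\|q\alpha_i\|\ll T^{1-d}$ for all $i$. As $(R+1)(d-1)\ge d$, we again have $\alpha\in\mathfrak M(T)$.
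\end{proof}

Summing over dyadic multiples of $T$ and using \eqref{eq:meas}, we obtain, under the same hypotheses,
\begin{equation}\label{eq:minor}
\mathbf N\int_{\TT^R\smallsetminus\mathfrak M(T)}|\cS(\alpha)|\,d\alpha\ll T^{-\nu\epsilon_0}.
\end{equation}

\section{Counting in boxes}\label{sec:boxes}

For $\xi\in\Lambda$ and $\mathcal A\subseteq W(\OO)$, put
\[
\mathcal N(\mathcal A)=\mathbf N\,\varrho\{x\in\mathcal A\cap\cU\cap Y:|e^{-\xi}x|\le3/4\}.
\]

\begin{lemma}\label{lem:upper}
If $\mathcal A$ is defined by conditions on at most two orbits, then $\mathcal N(\mathcal A)\ll\varrho(\mathcal A)^\delta$. In particular $\mathcal N(W(\OO))\ll1$, and
\begin{equation}\label{eq:sieve}
\mathcal N\{x_1\cdots x_n\ne0,\ \Nm\mathfrak g(x)>X\}\ll X^{-\delta}.
\end{equation}
\end{lemma}
\begin{proof}
Take $w_*=1_{\mathcal A}$, $w_0=1$, and a fixed $w_\infty\ge0$ equal to $1$ on $|x|\le3/4$. On $\mathfrak M(T)$ use $\cS\ll\varrho(\mathcal A)$. By orthogonality, \eqref{eq:meas} and \eqref{eq:minor},
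\[
\mathcal N(\mathcal A)\ll\varrho(\mathcal A)T^{\nu(K+\epsilon_0)}+T^{-\nu\epsilon_0},
\]
and we optimise $T$. If $\Nm\mathfrak g>X$, then $\Nm\mathfrak g_o>X^{1/n^2}$ for some $o$. So \eqref{eq:sieve} follows from Lemma \ref{lem:div}.
\end{proof}

For $\p\notin S$, let $\Omega_\p$ be the set of $x\in W(\OO_\p)$ such that $x\bmod\p\notin Z$ and, whenever $m_j>1$, the valuation of $x_j$ is $0$ or at least $m_j$. A \emph{test function} is a function
\[
\phi=\phi_\infty\,\phi_S\prod_{\p\notin S}1_{\Omega_\p}
\]
on $W(\Ad)$. Here $\phi_\infty$ is Lipschitz and supported in $|x|\le1/2$, and $\phi_S$ is locally constant and supported in $\prod_{\p\in S}W(\OO_\p)$. Define
\[
\Theta(\xi;\phi)=e^{-\langle\xi,\varpi\rangle}\sum_{x\in\pi^{-1}(U)(k)}\phi(e^{-\xi}x).
\]
The coordinates of the points counted are nonzero algebraic integers, so $\Theta$ vanishes outside $\Lambda$. On $\Lambda$ it equals $\mathbf N\int\phi(e^{-\xi}x)\,d\varrho$, the integral being over the points of $\cU\cap Y$ with nonzero coordinates.

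For $0\ne\eta\in\Lambda$, put
\[
\cJ=\{j:\langle\eta,D_j\rangle>0\},\qquad\cI=\{i:\langle\eta,\deg f_i\rangle>0\}.
\]
If $i\in\cI$, every monomial of $f_i$ contains a variable from $\cJ$. If $i\notin\cI$, none does.

\begin{prop}\label{prop:stretch}
For $\xi\in\Lambda$ we have $\Theta(\xi;\phi)\ll\sup|\phi_\infty|$. If $0\ne\eta\in\Lambda$ and $P_*=\min_{j\in\cJ}P_j$, then
\[
\Theta(\xi+\eta;\phi)-\Theta(\xi;\phi)\ll\|\phi_\infty\|_{\mathrm{Lip}}\,P_*^{-\delta}.
\]
The implied constants depend on $\phi_S$ only through its period and its maximum.
\end{prop}
\begin{proof}
The first claim follows from Lemma \ref{lem:upper}. For the second we may assume that $\|\phi_\infty\|_{\mathrm{Lip}}\le1$ and that $P_*$ is large. Let $Q$ be a sufficiently small power of $P_*$. At both $\xi$ and $\xi+\eta$ we make three changes, in this order.
\begin{enumerate}
\item Replace the conditions $x_j\ne0$ by $p\nmid x_j$, for a rational prime $p\in[Q,2Q]$.
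\item Replace the indicator function of $\mathfrak g(x)=\OO$ by $\sum\mu(\mathfrak q)$, summed over $\mathfrak q\mid\mathfrak g(x)$ with $\Nm\mathfrak q\le Q$.
\item Smooth $\phi_\infty$ at scale $1/Q$.
\end{enumerate}
Each change costs $O(Q^{-\delta})$. For the first and third this follows from Lemmas \ref{lem:div} and \ref{lem:upper}. In the second, the pointwise error vanishes if $\Nm\mathfrak g\le Q$ and is $O_\varepsilon(\Nm\mathfrak g^\varepsilon)$ otherwise, and we sum \eqref{eq:sieve} dyadically.

We are left with $O(Q)$ weights of level $O(Q^2)$, and for each we must compare the two values of $\mathbf N\int\cS$. Let $T$ be a large fixed power of $Q$, so that \eqref{eq:minor} applies and is $O(Q^{-2})$. Put $X=T^{\nu(A+1)}$ and
\[
\mathfrak A_i=\{a/q+\theta/N_i:\ q\in\ZZ,\ 1\le q\le X,\ a\in\mathfrak d^{-1},\ |\theta|\le X\}\subseteq\TT.
\]
Replacing a denominator by its norm shows that $\mathfrak M(T)\subseteq\prod_i\mathfrak A_i$. So we may integrate over this product.

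For $i\notin\cI$, neither $N_i$ nor $\mathfrak A_i$ changes from $\xi$ to $\xi+\eta$. For $i\in\cI$ we have $N_i\ge P_*$. So arcs with distinct centres are disjoint, and we use $(a/q,\theta)$ as parameters. Both expressions now become integrals of $\cS$ over one parameter space, of mass $X^{O(1)}$. It suffices to show that the two integrands differ by $O(X^{O(1)}P_*^{-\delta})$.

Fix the coordinates outside $\cJ$. Their measure is the same at $\xi$ and at $\xi+\eta$. The fibre of $\cU$ is either empty, or its complement lies in a hypersurface of bounded degree and so has measure $O(P_*^{-\delta})$. In the second case we drop the condition $x\in\cU$. Since $f_i(x)/N_i=f_i(e^{-\xi}x)$, we then integrate in both cases a function
\[
\Phi\bigl((x_j)_{j\in\cJ},(x_j/P_j)_{j\in\cJ}\bigr),
\]
with the same $\Phi$. It has period $X^{O(1)}$ in the first argument and Lipschitz norm $X^{O(1)}$ in the second.

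For each $\gamma$ with all $|\gamma_j|\le P_*^{1/2}$, split $u$ into residue classes and replace the sum over each class by an integral. After normalisation, the result does not depend on the $P_j$, and the total error is $O(X^{O(1)}P_*^{-\delta})$. The other $\gamma$ contribute $O(P_*^{-\delta})$ by \eqref{eq:gamma}.
\end{proof}

Next we identify the limits. We normalise Haar measures so that $\OO_\p$ and $k_\infty/\OO$ have volume $1$. Fix $\xi,\eta\in\Lambda$ with $\eta\ne0$, and fix $\gamma_j$ for $j\in\cJ$. Fix also a value $y$, with nonzero entries, of the other coordinates, over which $\cU\cap Y$ is not empty. Put $g(u)=(f_i(\gamma u^m,y))_{i\in\cI}$. Let $\phi=\prod_v\phi_v$ be a test function with nonnegative factors that are smooth at infinity. Assume that none of the functions $\Phi_v(u)=\phi_v(e^{-\xi}(\gamma u^m,y))$ is zero.

\begin{lemma}\label{lem:limit}
The image of $\Phi_v\,du$ under $g$ has a continuous density. Let $\sigma_v$ be its value at $0$. As $t\to\infty$, the contribution of the points $(\gamma u^m,y)$ to $\Theta(\xi+t\eta;\phi)$ tends to $c\prod_v\sigma_v$. Here $c>0$, and $c=1$ if $\Delta=0$ and $\xi=0$. The product converges when ordered by norm, and it is positive if all its factors are.
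\end{lemma}
\begin{proof}
First impose the condition $x\bmod\p\notin Z$ only for $\p$ in a finite set. The coordinates outside $\cJ$ are bounded, so prescribing $y$ is a congruence condition. By Lemma \ref{lem:upper} we may ignore the conditions $x_j\ne0$ for $j\in\cJ$. Thus we have a weight of fixed level.

Follow the previous proof with $T$ fixed. As $t\to\infty$, the sum $\mathcal S$ at the parameters $(a/q,\theta)$ tends to a constant times
\[
\int\prod_\p\Phi_\p(u)\,\psi((a/q)\cdot g(u))\,du\ \int\prod_{v\mid\infty}\Phi_v(u)\,\psi(\theta\cdot g(u))\,du,
\]
where the first integral is an average over residue classes. Now let $T\to\infty$. By \eqref{eq:meas}, \eqref{eq:minor} and Fatou's lemma, this expression is absolutely integrable over $(k/\mathfrak d^{-1})^{\cI}\times k_\infty^{\cI}$. It is the product of the Fourier transforms of the image measures. So Fourier inversion gives the densities and the limit formula, with an absolutely convergent product.

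By \eqref{eq:sieve}, the conditions at any set of primes of norm greater than $X$ change the count by $O(X^{-\delta})$, uniformly in $t$. This gives the formula in general. Suppose that all $\sigma_v>0$, and let $\sigma_\p^0\ge\sigma_\p$ be the density without the condition $x\bmod\p\notin Z$. The same estimate gives
\[
\prod_{X<\Nm\p\le X'}\sigma_\p/\sigma_\p^0=1+O(X^{-\delta}),
\]
so the product is positive.
\end{proof}

If $g$ is submersive at some zero where $\Phi_v>0$, then $\sigma_v>0$. If $g$ is submersive at all its zeros in the support of $\Phi_v$, then $\sigma_v$ is the integral of $\Phi_v$ against the Leray measure $|du/dg|_v$.

\section{Campana points of bounded height}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mathcal Z(z)=\sum H_L(Q)^{-z}$, summed over the Campana points $Q\in U$. Let $\mathcal Z_\cT(z)$ be the part coming from $\pi(\cT(k))$. By Lemma \ref{lem:big} we have $a>0$.

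\emph{Step 1. Unfolding.}
The bundle $\pi^*L^{-1}$ has a nowhere vanishing section of weight $[L]$. Let $\|x\|_v$ be its norm at $x\in\cT(k_v)$, and put $\|x\|_{\Ad}=\prod_v\|x\|_v$. Then $H_L(\pi(x))=\|x\|_{\Ad}$ for $x\in\cT(k)$, and $\|ce^\xi x\|_{\Ad}=e^{\langle\xi,L\rangle}\|x\|_{\Ad}$ for $c\in G(\Ad)^1$.

Let $\mathcal F$ be a relatively compact fundamental domain for $G(\Ad)^1/G(k)$. Enlarge $S$ so that $\mathcal F$ is integral outside $S$, and so that the torsor, the metric and the Campana condition have their standard integral descriptions there. For $\p\notin S$, properness and Lang's theorem show that each $G(k_\p)$-orbit in $\cT(k_\p)$ meets $\cT(\OO_\p)$ in exactly one $G(\OO_\p)$-orbit. Put $\phi_\p=1_{\Omega_\p}$.

For $v\in S$ the set $\pi(\cT(k_v))$ is compact. Choose a smooth, or locally constant, compactly supported function $\phi_v\ge0$ on $\cT(k_v)$ that is positive somewhere on each orbit, and divide it by its integral over the orbits. For finite $v\notin S_0$, multiply it by the indicator function of the local Campana condition, which is locally constant. Extend $\phi_v$ to $W(k_v)$, with compact support disjoint from $Z$. Given a Haar measure $dt=dc\,d\xi$ on $G(\Ad)$, we scale $\phi=\prod_v\phi_v$ so that
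\begin{equation}\label{eq:orbit}
\int_{G(\Ad)}\phi(t^{-1}x)\,dt=
\begin{cases}1&\text{if $\pi(x)$ satisfies the Campana conditions,}\\0&\text{otherwise,}\end{cases}
\end{equation}
for all $x\in\cT(\Ad)$.

Translating $\phi_v$ by $G(k_v)$ preserves \eqref{eq:orbit}. Using a cocharacter in the interior of $\Lambda$, we can thus move the supports at $v\in S$ as close to the origin as we wish. Put $\phi_z=\phi\,\|\cdot\|_{\Ad}^{-z}$, with the functions $\log\|\cdot\|_v$ extended from $\cT(k_v)$ to the support of $\phi_v$ in a Lipschitz, or locally constant, way. Then $\phi_{z,c}=\phi_z(c^{-1}\cdot)$ is a test function for every $c\in\mathcal F$. For $z$ in a vertical strip, its finite part has bounded period and size, and its Lipschitz norm is $O(1+|z|)$. Summing \eqref{eq:orbit} over $\pi^{-1}(U)(k)/G(k)$ gives, for $\Re z>a$,
\begin{equation}\label{eq:unfold}
\mathcal Z_\cT(z)=\int_{\mathcal F}\int_\Lambda e^{-\langle\xi,zL-\varpi\rangle}\Theta(\xi;\phi_{z,c})\,d\xi\,dc.
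\end{equation}
This converges absolutely by Proposition \ref{prop:stretch}.

\emph{Step 2. Meromorphic continuation.}
Divide $\Lambda$ into simplicial cones. On one of them, write $\xi=\sum_{l=1}^rt_l\eta_l$ with $t_l\ge0$. By Proposition \ref{prop:stretch}, increasing $t_l$ changes $\Theta$ by $O((1+|z|)e^{-\delta t_l})$, uniformly in the other coordinates. Let $\mathcal L_l$ denote the limit as $t_l\to\infty$. These limits commute, and $\Theta=\sum_{I\subseteq\{1,\dots,r\}}\Theta_I$ with
\[
\Theta_I=\prod_{l\in I}(1-\mathcal L_l)\prod_{l\notin I}\mathcal L_l\,\Theta\ll(1+|z|)\exp\Bigl(-\frac\delta r\sum_{l\in I}t_l\Bigr).
\]
The function $\Theta_I$ depends only on the $t_l$ with $l\in I$, and it is holomorphic in $z$. Up to a constant, its contribution to the inner integral in \eqref{eq:unfold} is
\begin{equation}\label{eq:terms}
\prod_{l\notin I}\frac1{\langle\eta_l,zL-\varpi\rangle}\int_{\RR_{\ge0}^I}\Theta_I\prod_{l\in I}e^{-t_l\langle\eta_l,zL-\varpi\rangle}\,dt_l.
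\end{equation}

We have $\langle\eta_l,L\rangle>0$ and $\langle\eta_l,aL-\varpi\rangle\ge0$. Equality holds exactly when $\eta_l$ lies in the face $\Lambda_0=\Lambda\cap(aL-\varpi)^\perp$, which has dimension $b$. Hence $(z-a)^b\mathcal Z(z)$ extends holomorphically to $\Re z>a-\delta$, with polynomial growth in vertical strips.

Landau's Tauberian theorem \cite[Theorem B]{PTZ} applies to Dirichlet series with nonnegative coefficients and these properties. It gives
\[
N_U(B)=\operatorname{Res}_{z=a}\bigl(\mathcal Z(z)B^z/z\bigr)+O(B^{a-\delta})
\]
for a smaller $\delta>0$. If there is no Campana point outside $\bigcup_jD_j$, then $N_U=0$. Otherwise it remains to show that the pole has order $b$.

\emph{Step 3. The order of the pole.}
Let $x^0\in\cT(k)$ lie over a Campana point outside $\bigcup_jD_j$. By \eqref{eq:orbit}, we may assume that $\phi(c_0^{-1}e^{-\xi_0}x^0)>0$ for some $c_0\in\mathcal F$ and $\xi_0\in\Lambda$. Write $x^0=\gamma(u^0)^m$.

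First apply Lemma \ref{lem:limit} at $\xi_0$ to $\phi(c_0^{-1}\cdot)$, with $\eta$ in the interior of $\Lambda$. The map $g$ is submersive at $u^0$, because $\cT$ is smooth and no $u_j^0$ vanishes. So all $\sigma_v$ are positive. They stay positive if we localise at infinity near a neighbouring zero of $g$ that avoids the preimage of a given proper closed subset of $V$. Therefore the Campana points in $\pi(\cT(k))$ are Zariski dense.

Now take $\eta$ in the relative interior of $\Lambda_0$. The part of $\OO(Y)$ of $\eta$-degree zero is $k[y]/(f_i:i\notin\cI)$, so this ring is a domain. By generic smoothness and a count of dimensions, $(f_i)_{i\in\cI}$ is submersive in the variables of $\cJ$ on a dense $G$-stable open subset of $Y$. By density, we may choose $x^0$ in this subset and over $U$.

Choose a test function $\phi'$ as in Lemma \ref{lem:limit} with $\phi'(e^{-\xi_0}x^0)>0$, such that $\phi'\le\phi_z(t^{-1}\cdot)$ for all $t\in G(\Ad)$ near $c_0$ and all real $z$ near $a$. Restricting the integral over $G(\Ad)/G(k)$ in \eqref{eq:unfold} to a neighbourhood of $c_0e^{\xi_0+\Lambda_0}$ gives, for real $z>a$ near $a$,
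\[
\mathcal Z(z)\gg\int_{\Lambda_0}e^{-(z-a)\langle\xi,L\rangle}\Theta(\xi_0+\xi;\phi')\,d\xi.
\]
By Lemma \ref{lem:limit}, $\Theta(\xi_0+t\eta;\phi')\gg1$ for large $t$. By Proposition \ref{prop:stretch}, the same bound holds on $\xi_0+t\eta+\Lambda_0$ for one large $t$. So $\mathcal Z(z)\gg(z-a)^{-b}$.
\end{proof}

\section{Rational points and Peyre's constant}\label{sec:Peyre}

\begin{proof}[Proof of Theorem \ref{thm:Peyre}]
The comparison of measures follows Salberger \cite{Sal} and Peyre \cite{Pey01}. Here $L=\varpi=-K_V$, $a=1$ and $b=r$. Let $\omega_G$ be an invariant form of top degree on $G$. Dividing $dx/df$ by $\omega_G$ gives a nowhere vanishing section of $\pi^*\omega_V$, and we use it to define $\|x\|_v$.

If $\omega$ is a local generator of $\omega_V$, then Peyre's local measure is $\tau_v=|\omega|_v/\|\omega\|_v$. Fubini's theorem therefore gives
\begin{equation}\label{eq:Fubini}
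\int_{\cT(k_v)}\frac{\phi_v(x)}{\|x\|_v}\Bigl|\frac{dx}{df}\Bigr|_v=\int_{\pi(\cT(k_v))}\Bigl(\int_{G(k_v)}\phi_v(t^{-1}x)\,|\omega_G|_v\Bigr)d\tau_v.
\end{equation}
Let $\lambda_\p=L_\p(1,\pic(\overline V))$, let $\lambda_v=1$ at the infinite places, and let $L^*$ be the leading coefficient at $1$ of the Artin $L$-function of $\pic(\overline V)$. With our normalisation of the additive measures, $\tau=L^*\prod_v\lambda_v^{-1}\tau_v$. We take
\[
dt=(L^*)^{-1}\prod_v\lambda_v|\omega_G|_v,
\]
and normalise $d\xi$ by the lattice dual to $\pic(V)$. By Ono's theorem \cite{Ono}, $\mathcal F$ has volume $\beta(V)/h$, where $h$ is the order of the kernel of $H^1(k,G)\to\prod_vH^1(k_v,G)$.

By \eqref{eq:orbit}, the product of \eqref{eq:Fubini} over all places is $\tau(\pi(\cT(\Ad)))$. It is unchanged if $\phi_1$ is translated by $c\in G(\Ad)^1$. By Lemma \ref{lem:limit}, this product converges and is the limit of $\Theta(t\eta;\phi_{1,c})$ for $\eta$ in the interior of $\Lambda$. Here we pass from smooth to Lipschitz functions by the first claim of Proposition \ref{prop:stretch}.

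In \eqref{eq:terms} only $I=\emptyset$ can give a pole of order $r$. Hence
\[
\lim_{z\to1}(z-1)^r\mathcal Z_\cT(z)=(r-1)!\,\alpha(V)\,\frac{\beta(V)}h\,\tau(\pi(\cT(\Ad))).
\]
Each point of $V(\Ad)^{\Br_1}$ lifts to exactly $h$ universal torsors. Summing over the torsors, we find that the coefficient of $P$ in degree $r-1$ is $\alpha(V)\beta(V)\tau(V(\Ad)^{\Br_1})$.

Finally, let $\theta$ be a finite product of nonnegative smooth, or locally constant, functions on the $V(k_v)$. We repeat the argument with $\phi\cdot(\theta\circ\pi)$ in place of $\phi$. The count weighted by $\theta$ then has the coefficient $\alpha(V)\beta(V)\int_{V(\Ad)^{\Br_1}}\theta\,d\tau$. This proves equidistribution. Since $V(\Ad)^{\Br_1}$ is open and $\tau$ has full support, it also shows that $V(k)$ is dense in $V(\Ad)^{\Br_1}$. The closed set $V(\Ad)^{\Br}$ lies between the two, so it equals $V(\Ad)^{\Br_1}$.
\end{proof}

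\section{Subvarieties of toric varieties}\label{sec:toric}

\begin{proof}[Proof of Theorem \ref{thm:toric}]
We work over $\bar k$. Let $Y$ and $\widetilde Y$ be the subschemes of $\A^n$ defined by the $f_i$ and by the $\tilde f_i$. Every component of $\widetilde Y$ has codimension at most $R$, so none lies in \eqref{eq:locus}. Thus $\widetilde Y$ is a complete intersection, and its singular locus has codimension $\sigma\ge C(d,R,s)\ge4$. The map $\widetilde Y\to Y$ is finite and surjective, so by the chain rule the same holds for $Y$.

A local complete intersection that is regular in codimension $3$ is locally factorial \cite[Exp.~XI, Cor.~3.14]{SGA2}. The rings $\OO(Y)$ and $\OO(\widetilde Y)$ are positively graded, so they are factorial and their units are constant.

Since the $\tilde f_i$ have no linear terms, the $u_j$ are linearly independent in the cotangent space of $\widetilde Y$ at the origin. They are therefore pairwise non-associated primes of $\OO(\widetilde Y)$. The ring $\OO(Y)/(x_j)$ is the ring of invariants of $\OO(\widetilde Y)/(u_j)$ under $\prod_i\mu_{m_i}$. So the $x_j$ are pairwise non-associated primes of $\OO(Y)$. In particular, the irrelevant locus $Z$ of $X$ meets $Y$ in codimension at least $2$.

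It follows that $Y\smallsetminus Z$ has only constant units and trivial Picard group. It is a torsor over $\overline V$ under the torus dual to $\pic(\overline X)$. The exact sequence of units and Picard groups of a torsor \cite[\S2.1]{CTS} shows that $\pic(\overline X)\to\pic(\overline V)$ is an isomorphism. So the torsor is universal, and the Cox ring of $\overline V$ is $\OO(Y\smallsetminus Z)=\OO(Y)$. The data of $V$ thus have type $(d,R,s)$ and satisfy the hypothesis of Theorem \ref{thm:main}.
\end{proof}

\end{document}
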